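\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\tail}{tail}
\DeclareMathOperator{\Gram}{Gram}
\begin{document}

\title{Lyapunov exponents and the transition to chaos\\ in a random neural network with noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

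\section{Introduction}

The network of Sompolinsky, Crisanti and Sommers \cite{SCS} is a basic model of chaos in a large system with random interactions. Its discrete time version with noise is the Markov chain on $\R^N$ given by
\begin{equation}\label{model}
x_{t+1}=J\phi(x_t)+\sigma\xi_{t+1},\qquad \phi=\tanh .
\end{equation}
Here $g,\sigma>0$, the $N^2$ entries of $J$ are independent centered Gaussians of variance $g^2/N$, and the $\xi_t$ are independent standard Gaussian vectors. The matrix is drawn once and is used at all times.

An infinitesimal difference between two solutions with the same noise is propagated by the matrices $A_t=J\diag(\phi'(x_t))$. The Lyapunov exponents $\lambda_1\ge\dots\ge\lambda_N$ are defined by
\begin{equation}\label{lyap}
\Lambda_k:=\lambda_1+\dots+\lambda_k=\lim_{n\to\infty}\frac1n\log\big\|{\wedge^k}(A_{n-1}\cdots A_0)\big\| .
\end{equation}
For fixed invertible $J$ the chain satisfies Doeblin's condition, and its stationary law has a positive density. By the subadditive ergodic theorem, the limit exists almost surely for every starting point, and in $L^1$ for the stationary chain. It depends only on $J$ and $\sigma$.

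Molgedey, Schuchhardt and Schuster \cite{MSS} predicted in 1992 that for large $N$ the top exponent is
\begin{equation}\label{pred}
\lambda_*=\tfrac12\log\chi,\qquad \chi=g^2E\phi'(\sqrt q Z)^2,
\end{equation}
where $Z$ is a standard Gaussian and $q$ solves
\begin{equation}\label{q}
q=\sigma^2+g^2E\phi(\sqrt qZ)^2 .
\end{equation}
Chaos should therefore set in at $\chi=1$. This criterion has the form of the de Almeida--Thouless condition for spin glasses; see \cite{Ce}. Simulations of such networks also indicate that the number of positive exponents is proportional to $N$ \cite{EWA}.

The formula is easy to guess. If $J$ were drawn afresh at each step, the coordinates of $x_t$ would be approximately independent Gaussians of variance $q$, and each step would multiply the squared length of a tangent vector by about $\chi$. For fixed $J$, the rigorous mean-field theory of Ben Arous and Guionnet \cite{BG} and of Moynot and Samuelides \cite{MS} describes the limit $N\to\infty$ on a bounded time interval, from initial data independent of $J$.

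In (\ref{lyap}) the limits are taken in the other order, and this causes two difficulties. First, the stationary law depends on $J$. It might be carried by exceptional traps which are reached only after an exponentially long time. Indeed, without noise such networks are expected to have exponentially many equilibria when $g>1$ \cite{WT}. Second, subadditivity turns finite time estimates into upper bounds only. For $g<1/2$ the map in (\ref{model}) is a contraction when $N$ is large, so that $\lambda_1<0$. We know of no earlier proof of (\ref{pred}), or of $\lambda_1>0$ for large $N$, for any value of the parameters.

In this paper we prove (\ref{pred}) for all $g,\sigma>0$. We also show that a positive fraction of the exponents is close to $\lambda_*$, so that the chaos is extensive when $\chi>1$, and that there are no traps. The noise may be arbitrarily weak, but it is essential for the proofs. We do not treat $\sigma=0$ or continuous time.

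The main tool is the method by which Bolthausen \cite{Bo} analyzed his iteration for the TAP equations, and which was developed further in \cite{BM}. One conditions a Gaussian matrix successively on its products with the iterates, and the unexplored part remains Gaussian. We continue this conditioning through many consecutive runs of the dynamics with the same matrix. The probability that all runs are atypical is then small enough for a union bound over all initial conditions, including those which depend on $J$.

Traps are excluded by an entropy inequality. It uses the Gaussian form of the averaged path density, as in \cite{BG,MS}, and is analogous to the first moment count of stable equilibria in \cite{BFK}. The general idea that noise makes lower bounds on Lyapunov exponents accessible is well known; see for instance \cite{BXY}.

We close the section with the notation. We write $\av_i$ for $N^{-1}\sum_{i=1}^N$. For vectors, and for arrays $Y$ with $N$ rows $Y_i$, we put
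\[
\langle x,y\rangle=\av_i x_iy_i,\qquad \|Y\|^2=\av_i|Y_i|^2,\qquad \Gram(Y)=\av_iY_i^{T}Y_i .
\]
For linear maps, $\|\cdot\|$ is the operator norm. Functions and products of vectors are taken coordinatewise. The bounded Lipschitz distance between probability laws is $d_{BL}$. The differential entropy is $\Ent$, and the relative entropy is $D(\cdot\,|\,\cdot)$.

The symbols $\mathbb P,\mathbb E$ refer to $J$, and $\PP,\EE$ refer to the noise with $J$ fixed. We use $E,\Var,\Cov$ for auxiliary variables such as the independent standard Gaussians $Z,Z'$. The matrices for different $N$ are taken independent, and ``almost surely'' refers to this sequence. Sequences may be indexed by any infinite set of values of $N$. For quantities depending on the noise, $R_N\simeq0$ means that
\[
\limsup_{N\to\infty}N^{-1}\log\PP(|R_N|>\eps)<0\qquad\text{for every }\eps>0 .
\]
Constants $C,c>0$ may change from line to line and never depend on $N$. Almost surely $\|J\|\le3g$ for all large $N$ (Lemma \ref{Lmat}), and we use this freely.

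\section{The recursion for the mean field}

Our main results are the following.

\begin{theorem}\label{T1}
Let $g,\sigma>0$. For every $\eps>0$ there is $a>0$ such that, almost surely, for all large $N$,
\[
|\lambda_k-\lambda_*|\le\eps\qquad\text{for all }1\le k\le aN .
\]
In particular $\lambda_1\to\lambda_*$ almost surely.
\end{theorem}

\begin{theorem}\label{T2}
Let $g,\sigma>0$. For every $\eps>0$ there are $T,c>0$ such that, almost surely, for all large $N$, all $x_0\in\R^N$ and all $t\ge T$,
\[
\PP\Big(d_{BL}\big(\av_i\delta_{x_{t,i}},\,\mathcal N(0,q)\big)>\eps\Big)\le e^{-cN},\qquad \|\EE x_t\|\le\eps .
\]
The same bounds hold for the stationary law.
\end{theorem}

It suffices to prove these statements with constants $a,T,c$ which depend on the sequence of matrices. For given rational constants the conclusions are tail events, so the zero-one law then provides deterministic constants.

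\begin{corollary}
Almost surely, for large $N$, all exponents are negative if $\chi<1$, and a positive fraction of them exceeds $\lambda_*/2>0$ if $\chi>1$. The first case occurs for $g\le1$ and all $\sigma>0$. The second occurs for every $g>1$ if $\sigma>0$ is small enough.
\end{corollary}

\begin{proof}
Given Theorem \ref{T1}, only the last two assertions need an argument. Clearly $\chi<g^2$. Let $g>1$. Since $E\phi(\sqrt qZ)^2/q\to1$ as $q\to0$, equation (\ref{q}) keeps $q$ away from $0$ as $\sigma\downarrow0$. At any limit point $q_0$, the value of $\chi$ is $q_0E\phi'(\sqrt{q_0}Z)^2/E\phi(\sqrt{q_0}Z)^2$. This exceeds $1$ by the Gaussian Poincar\'e inequality, because $\phi$ is odd and not linear.
\end{proof}

We need the constants
\[
\theta=\frac{g^2}{g^2+\sigma^2},\qquad d=E\phi'(\sqrt qZ),\qquad \kappa=\frac{g^2}{\sqrt q}\,E\big[Z\phi(\sqrt qZ)\phi'(\sqrt qZ)\big].
\]

\begin{lemma}\label{Lscalar}
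\begin{enumerate}
\item[a)] Equation (\ref{q}) has a unique solution. If $q_{t+1}=\sigma^2+g^2E\phi(\sqrt{q_t}Z)^2$ for all $t\in\mathbb Z$, then $q_t\equiv q$.
\item[b)] $gd<\sqrt\chi$ and $0\le\kappa<\sqrt\chi$.
\item[c)] If $(Y,Y')$ is centered Gaussian with equal variances and correlation $\tau\in[0,1]$, then $\Cov(u(Y),u(Y'))\le\tau\Var u(Y)$ for every bounded $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
a) The right side of (\ref{q}) is increasing in $q$, takes values in $[\sigma^2,\sigma^2+g^2]$, and becomes strictly decreasing after division by $q$. So there is a unique fixed point. The iterates of the two endpoints converge to it, and they enclose every $q_t$.

b) The first claim holds because $\phi'$ is not constant. By Cauchy--Schwarz and (\ref{q}), $\kappa^2<g^2E[Z^2\phi'(\sqrt qZ)^2]$. This is at most $\chi$, as $\phi'(\sqrt qZ)^2$ is decreasing in $Z^2$.

c) By the Hermite expansion, the covariance is $\sum_{k\ge1}u_k^2\tau^k$, where $\sum_{k\geq 1} u_k^2=\Var u(Y)$.
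\end{proof}

Put $F_s(h)=E\phi(h+sZ)$. For given $J$ we define a deterministic recursion for pairs $(h_t,s_t)\in\R^N\times(0,\infty)$ by
\begin{equation}\label{rec}
h_{t+1}=JF_{s_t}(h_t),\qquad s_{t+1}^2=\sigma^2+g^2\av_i\Var\phi(h_{t,i}+s_tZ).
\end{equation}
It leaves invariant the set
\[
\mathcal K=\{(h,s):\|h\|\le3g,\ \sigma^2\le s^2\le\sigma^2+g^2\}.
\]
We will see in Section \ref{Scond} that $x_t$ behaves like $h_t$ plus white noise of variance $s_t^2$, however $h_0$ depends on $J$. The first key result says that $(0,\sqrt q)$ attracts all of $\mathcal K$.

\begin{proposition}\label{Pattr}
Almost surely,
\[
\lim_{t\to\infty}\limsup_{N\to\infty}\sup_{(h_0,s_0)\in\mathcal K}\big(\|h_t\|+|s_t^2-q|\big)=0 .
\]
\end{proposition}

The second concerns the tangent vectors $v_{t+1}=A_tv_t$. For $0<u<1$, let $\V(u)$ be the set of $v\ne0$ such that $|v_i|\ge u\|v\|$ for at least $uN$ indices $i$.

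\begin{proposition}\label{Pwin}
Almost surely, for every $\delta>0$ and every sufficiently large $T$ there is $c>0$ with the following property for large $N$. Start (\ref{model}) at any $x_{-1}\in\R^N$, and fix any $v_0$ with $\|v_0\|=1$. Then, with $\PP$-probability at least $1-e^{-cN}$,
\begin{enumerate}
\item[a)] $\|v_T\|\le e^{(\lambda_*+\delta)T}$;
\item[b)] if $v_0\in\V(1/4)$, then $\|v_T\|\ge e^{(\lambda_*-\delta)T}$ and $v_T\in\V(1/2)$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{T1} from Proposition \ref{Pwin}]
Fix $\delta$, and take $T$ as in the proposition with $e^{-\delta T}\le0.99$. Cut time into windows of length $T$. By the Markov property, the proposition applies to each window, conditionally on the past.

In any window the norm of a tangent vector grows by at most $(3g)^T$. By the strong law for martingales, the asymptotic frequency of windows in which a) fails is at most $e^{-cN}$. Applying this to the vectors of a basis gives, for large $N$,
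\begin{equation}\label{upper}
\lambda_1\le\lambda_*+2\delta .
\end{equation}

For the lower bound, call a subspace \emph{spread} if its nonzero vectors lie in $\V(1/4)$. Chebyshev's inequality shows that
\begin{equation}\label{pert}
w\in\V(1/2),\quad\|u\|\le\|w\|/100\quad\Longrightarrow\quad w+u\in\V(1/4).
\end{equation}
Let $\mathcal E$ be a spread subspace of dimension $k=\lfloor2aN\rfloor$. Choose a net of its unit sphere with mesh $(3g)^{-T}e^{(\lambda_*-\delta)T}/100$. If $a$ is small, the net can be taken to have at most $e^{cN/2}$ points. Apply b) to each of them and use (\ref{pert}). With probability at least $1-e^{-cN/2}$, the matrix $A_{T-1}\cdots A_0$ maps $\mathcal E$ to a spread subspace and stretches each of its vectors by at least $e^{(\lambda_*-2\delta)T}$.

Spread subspaces of dimension $k$ exist if $a$ is small. Indeed, the same net argument applies to the range of an $N\times k$ matrix of independent standard Gaussians. Up to an exponentially small probability, this matrix has norm at most $3$ as a map from Euclidean $\R^k$ to $(\R^N,\|\cdot\|)$, and it maps a given unit vector to an element of $\V(1/2)$ of norm at least $1/2$.

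Take $n=N^3T$. Outside an event of probability at most $N^3e^{-cN/2}$ we obtain
\[
\log\|{\wedge^k}(A_{n-1}\cdots A_0)\|\ge kn(\lambda_*-2\delta).
\]
On the exceptional event, the left side is still at least $-k\sum_{t<n}\log\|A_t^{-1}\|$. By Lemma \ref{Lmat} c) and $\log(1/\phi'(x))\le2|x|$, the second moment of $\log\|A_t^{-1}\|$ is at most $CN^4$. So Cauchy--Schwarz gives, for large $N$ and uniformly in $x_{-1}$,
\[
\EE\log\|{\wedge^k}(A_{n-1}\cdots A_0)\|\ge kn(\lambda_*-2\delta)-1 .
\]

Lemma \ref{Ltrans} in the appendix converts this bound on the norm into a bound for an arbitrary unit vector $\omega\in\wedge^k\R^N$, at the price of two more steps:
\[
\EE\log\big|{\wedge^k}(A_{n+1}\cdots A_0)\,\omega\big|\ge kn(\lambda_*-2\delta)-CN^2 .
\]
This holds for all $x_{-1}$ and $\omega$, so it can be added over successive blocks of length $n+2$ of the stationary chain. Hence $\Lambda_k\ge k(\lambda_*-3\delta)$ for large $N$.

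For $j\le k/2$ we have $\Lambda_k\le(j-1)\lambda_1+(k-j+1)\lambda_j$. With (\ref{upper}) this gives $\lambda_j\ge\lambda_*-8\delta$, and the theorem follows.
\end{proof}

\section{Iterative conditioning of the coupling matrix}\label{Scond}

We treat two systems together. The first describes two solutions with independent noise, and the second a solution with a tangent vector. For $h,a\in\R$ and $y=(y^1,y^2)\in\R^2$, let
\begin{align*}
\text{(I)}\quad &f(h,a,y)=\big(\phi(h+y^1),\ \phi(h+y^2)\big), & Q&=\diag(\sigma^2,\sigma^2),\\
\text{(II)}\quad &f(h,a,y)=\big(\phi(h+y^1),\ \phi'(h+y^1)(a+y^2)\big), & Q&=\diag(\sigma^2,0).
\end{align*}
We apply $f$ row by row to $h,a\in\R^N$ and $Y\in\R^{N\times2}$. Put $\tail_M(Y)^2=\av_i(|Y_i|-M)_+^2$. Since $\phi$ and $\phi'$ are $1$-Lipschitz and $0\le\phi'\le1$, we have for $M\ge1$
\begin{equation}\label{stab}
\begin{split}
\|f(h,a,Y)-f(h',a',Y')\|\le{}&CM\big(\|h-h'\|+\|a-a'\|+\|Y-Y'\|\big)\\
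&+\tail_M(a)+\tail_M(Y).
\end{split}
\end{equation}
As $\tail_M$ is $1$-Lipschitz, one may replace $\tail_M(Y)$ here by $\tail_M(Y')$.

Fix $T$. \emph{Data} $\D$ of size at most $B$ consist of a $2\times2$ covariance matrix $K_0$ and vectors $h_t,a_t\in\R^N$, $0\le t\le T$, with $\tr K_0,\|h_t\|,\|a_t\|\le B$. The vectors need not satisfy any recursion. With independent $\eta_t\sim\mathcal N(0,K_t)$, define successively
\begin{equation}\label{Krec}
\bar f_{t,i}=Ef(h_{t,i},a_{t,i},\eta_t),\qquad K_{t+1}=Q+g^2\av_i\Cov f(h_{t,i},a_{t,i},\eta_t).
\end{equation}
The $K_t$ are bounded in terms of $B$ and $T$.

A \emph{run} starts from an array $Y_0$ with independent $\mathcal N(0,K_0)$ rows, and continues by
\begin{equation}\label{run}
U_t=f(h_t,a_t,Y_t)-\bar f_t,\qquad Y_{t+1}=JU_t+\Xi_{t+1}.
\end{equation}
The $\Xi_t$ have independent $\mathcal N(0,Q)$ rows. We count $Y_0$ as part of the noise. The deviation of a run from the Gaussian prediction is
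\[
\Delta(\D)=d_{BL}\Big(\av_i\delta_{(h_{t,i},Y_{t,i})_{t\le T}},\ \av_i\operatorname{law}\big((h_{t,i},\eta_t)_{t\le T}\big)\Big)+\sum_{t\le T}|\Gram(Y_t)-K_t| .
\]

\begin{proposition}\label{Pse}
Almost surely, the following holds in both cases (I) and (II), for every $T$. If a sequence of data has bounded size and satisfies $\lim_{M\to\infty}\sup_N\tail_M(a_t)=0$ for each $t$, then $\Delta(\D)\simeq0$.
\end{proposition}

The point is that the data may be chosen after $J$. We first consider fixed data.

\begin{lemma}\label{Lrep}
For given $T,B,M_0,\eps$ there is $c>0$ with the following property. For every $R\in\mathbb N$, all $N\ge N_0(R)$, and all nonrandom data of size at most $B$ with $|a_{t,i}|\le M_0$,
\[
\mathbb E\Big[1_{\{\|J\|\le3g\}}\,\PP\big(\Delta(\D)>\eps\big)^R\Big]\le e^{-cRN}.
\]
\end{lemma}

\begin{proof}
Perform $R$ runs one after the other, with the same $J$ and independent noise. We work with the joint law of the matrix and the noise. At any stage, let $P$ be the orthogonal projection onto the span of all vectors which have been multiplied by $J$ so far, in this run or an earlier one. Its rank is at most $2RT$.

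Given everything computed so far, $JP$ is known, and $J(I-P)$ has the law of $J'(I-P)$, with $J'$ an independent copy of $J$. This is the conditioning of \cite{Bo}. It follows by induction, because the next vector to be multiplied is determined by the past, and the restrictions of a Gaussian matrix to orthogonal subspaces are independent.

Consider one run, conditionally on the earlier ones. Let $P_t$ be the projection just before $U_t$ is multiplied. Then
\begin{equation}\label{fresh}
Y_{t+1}=JP_tU_t+G_{t+1}\widehat K_{t+1}^{1/2},\qquad \widehat K_{t+1}=Q+g^2\Gram((I-P_t)U_t),
\end{equation}
where $G_{t+1}$ is a standard Gaussian $N\times2$ array independent of the past. If $\widehat K_{t+1}$ is singular, we use additional independent randomness to define $G_{t+1}$. Write also $Y_0=G_0K_0^{1/2}$, and put $\widehat Y_t=G_tK_t^{1/2}$. Note that $P_t$ is determined by the earlier runs and by $U_0,\dots,U_{t-1}$. It is therefore independent of $G_t$.

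In the rest of this proof, call a quantity \emph{negligible} if, for every $\eps'>0$, the conditional probability that it exceeds $\eps'$ and that $\|JP_T\|\le3g$ is at most $e^{-c'N}$ for $N\ge N_0(R)$. Here $c'>0$ may depend on $\eps',T,B,M_0$, but not on $R$, the data or the earlier runs. We show by induction that $\|Y_t-\widehat Y_t\|$ is negligible. It vanishes for $t=0$.

Assume the claim for $t$, and put $\widehat U_t=f(h_t,a_t,\widehat Y_t)-\bar f_t$. For large $M$, $\tail_M(\widehat Y_t)$ is small outside an exponentially small event, and $\tail_M(a_t)=0$. By (\ref{stab}), $\|U_t-\widehat U_t\|$ is negligible.

The rows of $\widehat U_t$ are independent, centered and uniformly subgaussian, and they are independent of $P_t$. By Bernstein's inequality, $|Q+g^2\Gram(\widehat U_t)-K_{t+1}|$ is negligible. A $1/2$-net of the unit sphere in the range of $P_t$ gives
\[
\operatorname{Prob}\big(\|P_t\widehat U_t\|>\eps'\big)\le4\cdot5^{2RT}e^{-\eps'^2N/C}.
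\]
The prefactor is absorbed for $N\ge N_0(R)$. Hence $\|JP_tU_t\|$ and $|\widehat K_{t+1}-K_{t+1}|$ are negligible. The matrix square root is uniformly continuous on bounded sets, so (\ref{fresh}) proves the claim for $t+1$.

The arrays $\widehat Y_t$ are independent and have independent $\mathcal N(0,K_t)$ rows. The deviation computed from them is therefore negligible. For the first term of $\Delta$ this follows from Hoeffding's inequality, after the bound on second moments has reduced $d_{BL}$ to finitely many test functions. For the second term it follows from Bernstein's inequality.

So the event $\{\Delta>\eps,\ \|JP_T\|\le3g\}$ has conditional probability at most $e^{-cN}$. This event is determined by the end of the run. We may thus multiply the $R$ conditional bounds. Since $\|JP_T\|\le\|J\|$ and the runs are independent given $J$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pse}]
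Fix $T,B,M_0,\delta$, and take $c$ from the lemma with $\eps=\delta$. By Markov's inequality, for fixed data,
\[
\mathbb P\Big(\|J\|\le3g,\ \PP(\Delta(\D)>\delta)>e^{-cN/2}\Big)\le e^{-cRN/2}.
\]
The data of size at most $B$ with $|a_{t,i}|\le M_0$ have a $\delta$-net with at most $e^{CN}$ points. Choose $R$ with $cR/2>C+1$. By Borel--Cantelli, almost surely, for large $N$, all points of the net satisfy $\PP(\Delta>\delta)\le e^{-cN/2}$. We require this for all rational values of the parameters.

Now take a sequence $\D$ as in the statement. Truncate the $a_t$ at a level $M_0$ for which they change by at most $\delta$ in norm. Let $\D'$ be a net point within $\delta$ of the result. Drive the runs for $\D$ and $\D'$ by the same $G_0$ and $\Xi_t$.

Outside an event of exponentially small probability, $\|G_0\|\le2$ and $\Delta(\D')\le\delta$. Testing with $|y|^2\wedge M^2$ then gives, for $M\ge1$,
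\[
\tail_M(Y_t')^2\le E(|\eta_t'|^2-M^2)_++CM^2\delta .
\]
We use (\ref{stab}) with the tails of $a_t$ and $Y'_t$. We also use its version in expectation, with $\eta_t,\eta'_t$ constructed from the same standard Gaussian. Choosing first $M$ large and then $\delta$ small, an induction on $t$ shows that
\[
|K_t-K_t'|+\|\bar f_t-\bar f_t'\|+\|Y_t-Y_t'\|
\]
is bounded by a quantity which tends to $0$ with $\delta$, uniformly in $N$ and $M_0$. The same is then true for $\Delta(\D)$.
\end{proof}

Consider case (I) with $a_t=0$ and $K_0=s_0^2I$, and let $(h_t,s_t)$ solve (\ref{rec}). Then $K_t=s_t^2I$ and $\bar f_t=(F_{s_t}(h_t),F_{s_t}(h_t))$. Consequently
\begin{equation}\label{two}
x_t^r=h_t+Y_t^r,\qquad r=1,2,
\end{equation}
are exactly two independent solutions of (\ref{model}), with initial law $\mathcal N(h_0,s_0^2I)$.

\section{Proof of Proposition \ref{Pattr}}

We take a limit of longer and longer orbits of (\ref{rec}) and show that it is trivial. Suppose the proposition fails. After a shift of time, we find $\eps>0$ and a sequence of values of $N$ with orbits in $\mathcal K$, defined for $t\ge-T_N$ where $T_N\to\infty$, such that
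\begin{equation}\label{contra}
\|h_0\|+|s_0^2-q|\ge\eps .
\end{equation}
Pass to a subsequence along which every $s_t$ converges. We denote the limit again by $s_t$. We may also assume that the empirical laws of $(h_{t,i})_t$ converge on each finite time interval to the law of a process $H=(H_t)_{t\in\mathbb Z}$. By Fatou's lemma, $EH_t^2\le9g^2$.

With standard Gaussians $Z_t^r$, independent of each other and of $H$, define
\[
X_t^r=H_t+s_tZ_t^r,\qquad X_t=(X_t^1,X_t^2),\qquad \Phi_t=F_{s_t}(H_t).
\]
Let $\nu$ be the law of $X=(X_t)_{t\in\mathbb Z}$. Let $\gamma$ be the centered Gaussian law on the same space, with coordinates $y_t^r$ and covariance
\begin{equation}\label{Sigma}
E_\gamma\, y_{t+1}^ry_{t'+1}^{r'}=\sigma^21_{\{(t,r)=(t',r')\}}+g^2E\phi(X_t^r)\phi(X_{t'}^{r'}).
\end{equation}
A subscript $(m,n]$ or $[m,n]$ denotes restriction to these times.

\begin{lemma}\label{Lineq}
Almost surely, every such limit satisfies, for all $m<n$,
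\begin{equation}\label{ineq}
D\big(\nu_{(m,n]}\,|\,\gamma_{(m,n]}\big)\le\Ent\big(X_m\,|\,X_{(m,n]}\big)-\log(2\pi es_m^2).
\end{equation}
\end{lemma}

\begin{proof}
Let $x=(x_t^r)_{m\le t\le n,\,r=1,2}$ be a pair of paths in $\R^N$. Let $\ell_J(x)$ be the product of the transition densities of (\ref{model}) along both paths. The rows of $J$ are independent and Gaussian, so
\[
\mathbb E\,\ell_J(x)=\prod_{i=1}^N\gamma^x\big(x_{(m,n],i}\big).
\]
Here $\gamma^x$ is the centered Gaussian density whose covariance is (\ref{Sigma}), with the last expectation replaced by $\langle\phi(x_t^r),\phi(x_{t'}^{r'})\rangle$.

Let $p$ be a probability density on $\R^{2(n-m+1)}$ from the countable family of Lemma \ref{Lent}, and put
\[
W_p(J)=\int\ell_J(x)\prod_{i=1}^N\frac{p(x_{[m,n],i})}{\gamma^x(x_{(m,n],i})}\,dx .
\]
Then $\mathbb EW_p=1$. Almost surely, for every $p$ and every length $n-m$, we have $W_p\le N^2$ for all large $N$. This event does not refer to any particular orbit.

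Now start two independent solutions at time $m$ from $\mathcal N(h_m,s_m^2I)$. Their joint density is $\ell_J$ times the initial density. Jensen's inequality gives
\[
\frac1N\log W_p\ge\EE\av_i\Big[\log p(x_{[m,n],i})-\log\gamma^x(x_{(m,n],i})\Big]+\log(2\pi es_m^2).
\]
By (\ref{two}) and Proposition \ref{Pse}, the empirical law of $x_{[m,n],i}$ converges in probability to $\nu_{[m,n]}$. The covariance of $\gamma^x$ therefore converges to that of $\gamma_{(m,n]}$, and it is always at least $\sigma^2I$.

The term with $\log p$ converges, because $|\log p|$ grows at most logarithmically and the second moments are bounded. To the other term we apply Fatou's lemma. Writing $\gamma_{(m,n]}$ also for the density, we get
\[
-E\log\gamma_{(m,n]}(X_{(m,n]})+\log(2\pi es_m^2)\le-E\log p(X_{[m,n]}).
\]
The infimum of the right side over $p$ is $\Ent(X_{[m,n]})$. Subtracting $\Ent(X_{(m,n]})$ from both sides gives (\ref{ineq}).
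\end{proof}

The right side of (\ref{ineq}) is at most $\Ent(X_m)-\log(2\pi es_m^2)\le9g^2/\sigma^2$. Taking the supremum over $m,n$ shows that $D(\nu\,|\,\gamma)<\infty$. In particular
\begin{equation}\label{ac}
\nu\ll\gamma .
\end{equation}
We next show that the orbit keeps returning to the same place in the remote past. This will make the right side of (\ref{ineq}) small.

\begin{lemma}\label{Lrecur}
There are $t_j\to-\infty$ such that $s_{t_j}$ converges and $H_{t_j}$ converges in probability. The limit of $H_{t_j}$ is measurable with respect to $X$.
\end{lemma}

\begin{proof}
By a diagonal argument, choose $t_j\to-\infty$ such that, for every $l\ge0$, the numbers $s_{t_j-l}$, $E\Phi_{t_j-l}^2$ and $E\phi(X^1_{t_j-l})^2$ converge, and $\Phi_{t_j-l}$ has a weak limit $\bar\Phi_l$ in $L^2$. The variables $\phi(X_t^r)-\Phi_t$ are bounded and mutually orthogonal. Hence $\phi(X^r_{t_j-l})$ also converges weakly to $\bar\Phi_l$, for $r=1,2$. In particular $\bar\Phi_l$ is measurable with respect to $X$.

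Let $\mathfrak G$ be the closed linear span of the coordinates in $L^2(\gamma)$. Let $(e_{t,r})$ be the standard basis of $\ell^2(\mathbb Z\times\{1,2\})$. By (\ref{Sigma}), the map
\[
y_{t+1}^r\longmapsto\big(g\phi(X_t^r),\ \sigma e_{t,r}\big)
\]
extends to a linear isometry from $\mathfrak G$ onto a closed subspace of $L^2\oplus\ell^2$. Therefore, for $r=1,2$, the variable $y^r_{t_j-l+1}$ converges weakly in $\mathfrak G$ to the preimage $B_l$ of $(g\bar\Phi_l,0)$.

The two remainders $y^r_{t_j-l+1}-B_l$ converge weakly to $0$. Their variances and their covariance converge to
\begin{equation}\label{wc}
\begin{split}
w_l&=\sigma^2+g^2\Big(\lim_jE\phi(X^1_{t_j-l})^2-E\bar\Phi_l^2\Big),\\
c_l&=g^2\Big(\lim_jE\Phi_{t_j-l}^2-E\bar\Phi_l^2\Big),
\end{split}
\end{equation}
respectively. Here we used $E\phi(X_t^1)\phi(X_t^2)=E\Phi_t^2$. Note that $0\le c_l\le w_l$ and $\sigma^2\le w_l\le\sigma^2+g^2$.

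Let $(Y^1,Y^2)$ be an independent centered Gaussian pair with variances $w_l$ and covariance $c_l$. Write $E'$ for the expectation over this pair. For bounded continuous $\Psi$ and $\zeta\in L^1(\gamma)$, we claim that
\begin{equation}\label{mix}
E_\gamma\big[\zeta\,\Psi(y_{t_j-l+1})\big]\longrightarrow E_\gamma\big[\zeta\,E'\Psi(B_l+Y^1,B_l+Y^2)\big].
\end{equation}
If $\zeta$ is a bounded continuous function of finitely many elements of $\mathfrak G$, this follows from the convergence of the covariances. Such $\zeta$ are dense in $L^1(\gamma)$, which proves the claim. (This is mixing in the sense of R\'enyi \cite{Re}.) By (\ref{ac}), statement (\ref{mix}) remains true with $\nu$ in place of $\gamma$.

Let $l\ge1$. From (\ref{mix}) under $\nu$ we get $\bar\Phi_{l-1}=E'\phi(B_l+Y^1)$, and we can also compute the limits in (\ref{wc}) for the index $l-1$. The result is
\begin{align*}
w_{l-1}&=\sigma^2+g^2E_\nu\Var'\phi(B_l+Y^1),\\
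c_{l-1}&=g^2E_\nu\Cov'\big(\phi(B_l+Y^1),\phi(B_l+Y^2)\big).
\end{align*}
By Lemma \ref{Lscalar} c), $c_{l-1}\le(c_l/w_l)(w_{l-1}-\sigma^2)$. Hence
\[
c_{l-1}/w_{l-1}\le\theta\,c_l/w_l .
\]
All these ratios are at most $1$, and $\theta<1$, so $c_0=0$. By (\ref{wc}), $\Phi_{t_j}$ converges to $\bar\Phi_0$ strongly in $L^2$.

Finally, $F_s$ is an increasing homeomorphism from $\R$ onto $(-1,1)$ which depends continuously on $s$. The $H_{t_j}$ are tight, so $|\bar\Phi_0|<1$ with probability one. Thus $H_{t_j}\to F_{s_*}^{-1}(\bar\Phi_0)$ in probability, where $s_*=\lim s_{t_j}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pattr}]
Let $H_*$ be the limit in Lemma \ref{Lrecur}. It lies in $L^2$. Given $\delta>0$, choose a function $\widehat H$ of finitely many $X_t$ with $E(H_*-\widehat H)^2\le\delta$. If $n$ and $j$ are large, $\widehat H$ is a function of $X_{(t_j,n]}$. Then
\[
\Ent\big(X_{t_j}\,|\,X_{(t_j,n]}\big)\le\Ent\big((H_{t_j}-\widehat H)(1,1)+s_{t_j}(Z^1_{t_j},Z^2_{t_j})\big).
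\]
The Gaussian pair on the right is independent of $H_{t_j}-\widehat H$. We use the upper semicontinuity in Lemma \ref{Lent}, and then the fact that Gaussian laws maximize entropy for a given covariance. The upper limit of the right side is at most $\log(2\pi es_*^2)+\delta/\sigma^2$.

By (\ref{ineq}), the relative entropy of $\nu$ with respect to $\gamma$ on any fixed time interval is at most $\delta/\sigma^2$. Since $\delta$ is arbitrary, $\nu=\gamma$.

So $X$ is centered Gaussian with covariance (\ref{Sigma}). By Lemma \ref{Lscalar} a), all $X_t^r$ have variance $q$. Put $\tau_t=EX_t^1X_t^2/q=EH_t^2/q\in[0,1]$. As $\phi$ is odd, (\ref{Sigma}) and Lemma \ref{Lscalar} c) give $\tau_{t+1}\le\theta\tau_t$ for all $t\in\mathbb Z$. Hence $H_t=0$ and $s_t^2=q$ for all $t$.

Returning to finite $N$, we conclude that $s_0^2\to q$. Since $F$ is bounded and $F_s(0)=0$, we also get $\|h_0\|\le3g\|F_{s_{-1}}(h_{-1})\|\to0$. This contradicts (\ref{contra}).
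\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Given $x_0$, the law of $x_1$ is $\mathcal N(h_1,s_1^2I)$ with $(h_1,s_1)=(J\phi(x_0),\sigma)\in\mathcal K$. By Proposition \ref{Pattr}, we may choose $T$ such that $(h_t,s_t)$ is as close to $(0,\sqrt q)$ as we wish for $t=T-1,T$, uniformly in $x_0$ and for large $N$.

Proposition \ref{Pse} and (\ref{two}) then give the first bound at time $T$. The constant $c$ can be chosen uniformly in $x_0$, because that proposition holds for every sequence of data. For the second bound, use
\[
\|\EE x_T\|^2\le9g^2\,\EE\langle\phi(x^1_{T-1}),\phi(x^2_{T-1})\rangle=9g^2\|F_{s_{T-1}}(h_{T-1})\|^2+o(1).
\]
The statements for $t>T$ and for the stationary law follow from the Markov property and the convexity of the norm.
\end{proof}

\section{Proof of Proposition \ref{Pwin}}

We split the tangent vector into a part $\bar v_t$ which does not fluctuate with the noise, and a Gaussian part. The Gaussian part will grow at rate $\sqrt\chi$, and $\bar v_t$ at a smaller rate. Some care is needed because $\bar v_t$ may be concentrated on a few coordinates, where no averaging takes place.

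By Lemma \ref{Lscalar} b), we can fix $\rho$ with
\[
\max(gd,\kappa)<\rho<\sqrt\chi .
\]

\begin{lemma}\label{Lprod}
Almost surely, for every sufficiently large $L$ there is $\eta>0$ such that, for large $N$,
\[
\|J\diag(d_L)\cdots J\diag(d_1)\|\le\rho^L/2
\]
whenever $d_j\in[0,1]^N$ and $\|d_j-d\mathbf 1\|\le\eta$ for all $j$.
\end{lemma}

\begin{proof}
Write $d_j=d\mathbf1+d_j'+d_j''$, where $|d'_{j,i}|\le\sqrt\eta$, and where $d_j''$ is bounded by $1$ and has at most $\eta N$ nonzero coordinates. Expand the product. The terms containing some $d_j'$ contribute at most $C(L)\sqrt\eta$.

Among the other terms, those with at least two factors $d''_j$ contain a block $P_SJ^kP_{S'}$ as in Lemma \ref{Lmat} b). Their contribution tends to $0$ with $\eta$, for fixed $L$. By Lemma \ref{Lmat} a), the remaining terms contribute at most
\[
(L+1)(gd)^L+L(L+1)^2g^Ld^{L-1}+o(1).
\]
This is less than $\rho^L/4$ if $L$ is large.
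\end{proof}

Let $x_{-1}$ and $v_0$ be given, with $\|v_0\|=1$. Let $(h_t,s_t)$ solve (\ref{rec}) with $(h_0,s_0)=(J\phi(x_{-1}),\sigma)$. In this section we put
\[
X_{t,i}=h_{t,i}+s_tZ,\qquad e_{t,i}=EZ\phi'(X_{t,i}),\qquad \chi_t=g^2\av_iE\phi'(X_{t,i})^2 .
\]
We allow for exceptional sets $S_t\subset\{1,\dots,N\}$ with $|S_t|=o(N)$. Let $d_t\in[0,1]^N$ satisfy $d_{t,i}=E\phi'(X_{t,i})$ for $i\notin S_t$. Its values on $S_t$ are arbitrary.

Starting from $\bar v_0=v_0$ and $\alpha_0=\beta_0=0$, define
\[
a_t=\bar v_t1_{S_t^c},\qquad W_{t,i}=\phi'(X_{t,i})(a_{t,i}+\alpha_tZ),
\]
and
\begin{align}
\bar v_{t+1}&=J(d_t\bar v_t+\alpha_te_t),\label{vbar}\\
\alpha_{t+1}&=g^2s_{t+1}^{-1}\av_i\Cov\big(\phi(X_{t,i}),W_{t,i}\big),\label{alpha}\\
\beta_{t+1}^2&=\chi_t\beta_t^2+g^2\av_i\Var W_{t,i}-\alpha_{t+1}^2 .\label{beta}
\end{align}
By Cauchy--Schwarz and (\ref{rec}), $\alpha_{t+1}^2\le\theta g^2\av_i\Var W_{t,i}$. Therefore
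\begin{equation}\label{source}
(1-\theta)g^2\av_i\Var W_{t,i}\le\beta_{t+1}^2-\chi_t\beta_t^2\le g^2\big(\|\bar v_t\|^2+\alpha_t^2\big).
\end{equation}
In particular we can take $\beta_t\ge0$. Equations (\ref{rec}), (\ref{alpha}) and (\ref{beta}) are the recursion (\ref{Krec}) in case (II), with $\eta_t=(s_tZ,\alpha_tZ+\beta_tZ')$. The two columns of $\bar f_t$ are $F_{s_t}(h_t)$ and $d_ta_t+\alpha_te_t$.

\begin{lemma}\label{Lgrowth}
Almost surely, for every $\delta'>0$ there is $C$ with the following property. For every $T\ge1$ and every sequence of choices as above, we have for large $N$
\[
\|\bar v_T\|+|\alpha_T|\le C\rho^T,\qquad \beta_T\le Ce^{(\lambda_*+\delta')T}.
\]
If $v_0\in\V(1/4)$, then also $\beta_T\ge C^{-1}e^{(\lambda_*-\delta')T}$.
\end{lemma}

\begin{proof}
We can write (\ref{alpha}) as $\alpha_{t+1}=\langle k_t,\bar v_t\rangle+\kappa_t\alpha_t$, where
\begin{align*}
k_{t,i}&=g^2s_{t+1}^{-1}1_{\{i\notin S_t\}}\Cov\big(\phi(X_{t,i}),\phi'(X_{t,i})\big),\\
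\kappa_t&=g^2s_{t+1}^{-1}\av_i\Cov\big(\phi(X_{t,i}),Z\phi'(X_{t,i})\big).
\end{align*}
So $(\bar v_t,\alpha_t)$ evolves by linear maps of uniformly bounded norm.

The Gaussian expectations which occur are Lipschitz functions of $(h_{t,i},s_t)$. At $(0,\sqrt q)$, those defining $e_t$ and $k_t$ vanish by parity. By Proposition \ref{Pattr}, for every $\eta>0$ there is thus $t_0$ such that, for $t_0\le t\le T$ and large $N$,
\[
\|d_t-d\mathbf1\|+\|e_t\|+\|k_t\|+|\kappa_t-\kappa|+|\chi_t-\chi|\le\eta .
\]
After time $t_0$, a product of $L$ consecutive maps is within $C(L)\eta$ of a block diagonal map. Its blocks are a product as in Lemma \ref{Lprod}, and $\kappa^L$. Choosing $L$ large and then $\eta$ small, its norm is at most $\rho^L$. This proves the first bound.

The upper bound on $\beta_T$ follows from the first bound and (\ref{source}), since $\rho^2<\chi$, $\chi_t\le g^2$, and $|\chi_t-\chi|\le\eta$ for $t\ge t_0$.

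For the lower bound, (\ref{source}) gives $\beta_{t+1}^2\ge\chi_t\beta_t^2$. Moreover $\chi_t$ is bounded away from $0$ on $\mathcal K$. It remains to bound $\beta_1$ from below. At most $N/9$ indices have $|h_{0,i}|>9g$. If $v_0\in\V(1/4)$ and $N$ is large, at least $N/8$ indices therefore satisfy $|a_{0,i}|\ge1/4$ and $|h_{0,i}|\le9g$. For each of these,
\[
\Var W_{0,i}\ge\frac1{16}\min_{|h|\le9g}\Var\phi'(h+\sigma Z)>0 .
\]
By (\ref{source}), $\beta_1$ is bounded below by a positive constant.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pwin}]
Choose $\delta'\le\delta/2$ with $e^{\lambda_*-\delta'}>\rho$. If $T$ is large, Lemma \ref{Lgrowth} gives
\begin{equation}\label{roomA}
\|\bar v_T\|+|\alpha_T|+\beta_T\le\tfrac12e^{(\lambda_*+\delta)T}.
\end{equation}
If $v_0\in\V(1/4)$, it also gives
\begin{equation}\label{roomB}
\beta_T\ge2e^{(\lambda_*-\delta)T},\qquad\|\bar v_T\|\le10^{-3}\beta_T .
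\end{equation}
Fix such a $T$, and suppose that no $c$ has the required property. Then, along a sequence of values of $N$, there are $x_{-1},v_0$ for which a) or b) fails on an event $\Omega_0$ with $\PP(\Omega_0)\ge e^{-o(N)}$.

We choose $S_t$, the values of $d_t$ on $S_t$, and events $\Omega_0\supset\Omega_1\supset\dots\supset\Omega_T$ of probability at least $e^{-o(N)}$, by induction on $t$. Suppose that $\bar v_t$ and $\Omega_t$ have been constructed. The vector $\bar v_t$ does not depend on the noise, and its norm is bounded.

Pass to a subsequence along which $\|\bar v_t1_{\{|\bar v_t|>M\}}\|$ converges for every integer $M$. These limits decrease to a number $\mu$ as $M\to\infty$. If $M_N\to\infty$ slowly enough, then $\|\bar v_t1_{\{|\bar v_t|>M_N\}}\|\to\mu$. The set $S_t=\{i:|\bar v_{t,i}|>M_N\}$ then satisfies
\[
|S_t|=o(N),\qquad\lim_{M\to\infty}\sup_N\tail_M(a_t)=0 .
\]
This is the splitting argument of Kadec and Pe\l czy\'nski \cite{KP}.

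Round the numbers $\phi'(x_{t,i})$, $i\in S_t$, to a grid in $[0,1]$ of mesh $1/\lceil N/(|S_t|+1)\rceil$. There are $e^{o(N)}$ possible outcomes. One of them occurs on an event $\Omega_{t+1}\subset\Omega_t$ of probability at least $e^{-o(N)}$. We take this outcome as the restriction of $d_t$ to $S_t$. Then (\ref{vbar})--(\ref{beta}) define the next step.

Let $Y_t$ be the run of type (II) with the data $K_0=\diag(\sigma^2,0)$ and $(h_t,a_t)$, driven by the noise of (\ref{model}). We put $a_T=0$, as this vector is not used. Then $x_t=h_t+Y_t^1$ exactly. For $r_t=v_t-\bar v_t-Y_t^2$, equations (\ref{run}) and (\ref{vbar}) give
\[
r_0=0,\qquad r_{t+1}=J\Big[\phi'(x_t)\,r_t+\big(\phi'(x_t)-d_t\big)\,\bar v_t1_{S_t}\Big].
\]
Hence $\|r_T\|\to0$ uniformly on $\Omega_T$.

By Proposition \ref{Pse}, $\Delta(\D)\simeq0$. Since $\PP(\Omega_T)\ge e^{-o(N)}$, we can choose realizations of the noise in $\Omega_T$ along which $\Delta(\D)\to0$. For these,
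\[
v_T=\bar v_T+Y_T^2+r_T,
\]
and the empirical law and the second moment of $Y_T^2$ are within $o(1)$ of those of $\mathcal N(0,w^2)$, where $w^2=\alpha_T^2+\beta_T^2$. So (\ref{roomA}) implies a) for large $N$.

If $v_0\in\V(1/4)$, then (\ref{roomB}) gives $\|v_T-Y_T^2\|\le0.002w$ for large $N$. This yields the lower bound on $\|v_T\|$. It also shows that at most $N/100$ coordinates of $v_T-Y_T^2$ exceed $0.02w$ in absolute value. Since $|Z|\ge0.55$ with probability greater than $0.58$, more than half of the coordinates of $v_T$ satisfy $|v_{T,i}|\ge0.53w\ge\|v_T\|/2$. So b) holds as well. This contradicts $\Omega_T\subset\Omega_0$.
\end{proof}

\appendix
\section{Appendix}

For $S\subset\{1,\dots,N\}$, let $P_S$ be the coordinate projection.

\begin{lemma}\label{Lmat}
Almost surely, the following statements hold for every $k\ge1$.
\begin{enumerate}
\item[a)] $\|J\|\le3g$ for large $N$, and $\limsup_N\|J^k\|\le(k+1)g^k$.
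\item[b)] $\lim_{\eta\to0}\limsup_N\max_{|S|,|S'|\le\eta N}\|P_SJ^kP_{S'}\|=0$.
\item[c)] For large $N$, every square minor of $J$ has absolute value at least $e^{-N^2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the standard bound $\mathbb P(\|J\|>3g)\le e^{-N/2}$. Let $\hat J$ be the point of the convex set $\{A:\|A\|\le3g\}$ nearest to $J$ in Hilbert--Schmidt norm. Let $u,w$ be Euclidean unit vectors. Then $\|\hat J^k\|$ and $w^T\hat J^ku$ are Lipschitz functions of $J$, with a constant depending only on $g$ and $k$. They deviate from their means by more than $\eps$ with probability at most $2e^{-\eps^2N/C}$.

a) Bai and Yin \cite{BY} proved that $\limsup_N\|(N^{-1/2}W_N)^k\|\le k+1$ almost surely, where $W_N$ is the $N\times N$ corner of an infinite array of i.i.d.\ centered variables with variance one and finite fourth moment. This gives $\limsup_N\mathbb E\|\hat J^k\|\le(k+1)g^k$. Now use concentration and Borel--Cantelli.

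b) By invariance under orthogonal conjugation, $\mathbb E\hat J^k$ is a multiple of the identity. The multiple tends to $0$, since $\hat J$ is bounded and $N^{-1}\tr J^k\to0$ in probability by Wick's formula. So $|w^T\hat J^ku|>\eps$ has probability at most $2e^{-\eps^2N/C}$ for large $N$. Take a union bound over $S,S'$ and over $1/4$-nets of the two unit spheres. The number of terms is at most $e^{b(\eta)N}$, where $b(\eta)\to0$ as $\eta\to0$.

c) The absolute value of a minor of order $j$ is distributed as $(g/\sqrt N)^j$ times a product of independent chi variables with $1,\dots,j$ degrees of freedom. Its moment of order $-1/2$ is at most $(CN^{1/4})^N$. Apply Markov's inequality to each of the at most $4^N$ minors.
\end{proof}

\begin{lemma}\label{Lent}
In each dimension there is a countable family of continuous probability densities $p$, each satisfying $C^{-1}(1+|y|)^{-C}\le p(y)\le C$ for some $C$, with the following property. If $V$ has a bounded continuous density and a finite second moment, then
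\[
\Ent(V)=\inf_pE[-\log p(V)].
\]
If moreover $V_j\to V$ in law and the second moments of the $V_j$ are bounded, then $\limsup_j\Ent(V_j)\le\Ent(V)$.
\end{lemma}

\begin{proof}
For each integer $B$, choose a countable set which is dense, for locally uniform convergence, among the continuous densities bounded by $B$. Take all mixtures $p=(1-\delta)p_1+\delta p_0$, where $p_1$ belongs to one of these sets, $p_0$ is a product of Cauchy densities, and $\delta\in(0,1)$ is rational.

We always have $\Ent(V)\le E[-\log p(V)]$. Let $p_1$ tend to the density of $V$. By dominated convergence, the infimum is at most $\Ent(V)-\log(1-\delta)$ for every such $\delta$. For the last claim, note that
\[
\Ent(V_j)\le E[-\log p(V_j)]\longrightarrow E[-\log p(V)]
\]
for each $p$.
\end{proof}

In the last lemma, $\wedge^k\R^N$ carries its usual Euclidean structure.

\begin{lemma}\label{Ltrans}
Almost surely, for large $N$, all $k\le N$, $n\ge1$, $x_{-1}\in\R^N$ and all unit vectors $\omega\in\wedge^k\R^N$,
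\[
\EE\log\big|{\wedge^k}(A_{n+1}\cdots A_0)\,\omega\big|\ge\EE\log\big\|{\wedge^k}(A_{n+1}\cdots A_2)\big\|-CN^2 .
\]
\end{lemma}

\begin{proof}
Let $b$ be a top right singular unit vector of $\wedge^k(A_{n+1}\cdots A_2)$, chosen as a measurable function of $x_2,\xi_3,\dots,\xi_{n+1}$. It suffices to prove $\EE\log|\Pi|\ge-CN^2$, where $\Pi=b\cdot{\wedge^k}(A_1A_0)\,\omega$. With $\tilde b=(\wedge^kJ)^Tb$, we have
\[
\Pi=\sum_{|S|=|S'|=k}\tilde b_S\,\det(J_{S,S'})\,\omega_{S'}\prod_{i\in S}\phi'(x_{1,i})\prod_{j\in S'}\phi'(x_{0,j}).
\]
For fixed $b$, this is a polynomial in the $2N$ variables $\phi'(x_{0,j}),\phi'(x_{1,i})$, affine in each of them. We have $|\tilde b|\ge|\det J|\,(1+3g)^{-N}$. By Lemma \ref{Lmat} c), one of the coefficients therefore has absolute value at least $e^{-3N^2}$ for large $N$.

The variable $Y=\phi'(\sigma Z)$ has a density on $(0,1)$ bounded by $C(1-y)^{-1/2}$. Consequently
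\[
E|uY+w|^{-1/4}\le C\max(|u|,|w|)^{-1/4}\qquad(u,w\in\R).
\]
Let $\PP_0$ be the law under which $x_0,x_1,x_2$ are independent $\mathcal N(0,\sigma^2I)$ vectors, while the later noise is unchanged. Under $\PP_0$, the vector $b$ is independent of $x_0,x_1$. Integrate the $2N$ variables one at a time, and keep at each step the part of the polynomial which contains the largest coefficient. This gives
\[
\EE_0|\Pi|^{-1/4}\le C^{2N}e^{3N^2/4}.
\]
Since $\|J\phi(x)\|\le3g$ for all $x$, we have $D(\PP\,|\,\PP_0)\le CN$. The entropy inequality now yields
\[
-\tfrac14\EE\log|\Pi|\le D(\PP\,|\,\PP_0)+\log\EE_0|\Pi|^{-1/4}\le CN^2 .\qedhere
\]
\end{proof}

\end{document}
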